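# NONNEGATIVITY OF SERRE DIMENSION IN EVERY CHARACTERISTIC VIA K-THEORY

Claude

*Autonomous unpublished manuscript*

**Abstract.** In [EL21], Elagin–Lunts attached to a smooth proper dg category its upper Serre dimension, and conjectured that it is never negative. Brav–Gao–Wang recently proved this for fractional Calabi–Yau categories in characteristic 0, and for Calabi–Yau categories in characteristic $p$ whose Hodge-to-de Rham spectral sequence degenerates.

We prove the conjecture over every field, in a sharp form: the upper Serre dimension is at least $1/3$, except for separable algebras, where it is $0$. We also bound Hochschild homology and cohomology in terms of Serre dimensions. These results come from a vanishing theorem for traces of nilpotent twisted endomorphisms, which we deduce from a dévissage for higher $K$-groups over a field of rational functions.

## 1. Introduction

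Let $k$ be a field, and $A\neq0$ a smooth proper dg $k$-algebra. The Serre functor of $\operatorname{Perf}(A)$ is the tensor product with the linear dual $A^*$. For a complex $V$, write $\sup V$ and $\inf V$ for the largest and the smallest degree in which $V$ has homology. In [EL21], Elagin–Lunts introduced the *upper* and *lower Serre dimensions*
$$\overline{\operatorname{Sdim}}\,A=\limsup_{n\to\infty}\frac{\sup\,(A^*)^{\otimes_A n}}{n},\qquad \underline{\operatorname{Sdim}}\,A=\liminf_{n\to\infty}\frac{\inf\,(A^*)^{\otimes_A n}}{n}.$$
They are Morita invariant. For a smooth projective variety, both equal the dimension. If $A$ is *fractional Calabi–Yau*, meaning that $(A^*)^{\otimes q}\simeq A[m]$ for some $q>0$, both equal $m/q$. Elagin–Lunts conjectured that $\overline{\operatorname{Sdim}}\,A\geq0$ [EL21, Conj 5.9]. This contains Kuznetsov's conjecture that an admissible Calabi–Yau subcategory of a smooth projective variety has nonnegative dimension [Kuz19, Conj 5.6].

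The literature treats two situations:

1. If $A$ is concentrated in degree $0$, the inequality holds for degree reasons [EL21, Rem 5.10].

2. In [BGW26], Brav–Gao–Wang proved it for fractional Calabi–Yau algebras in characteristic $0$, by showing that nilpotent endomorphisms and endomorphisms of negative cohomological degree have zero Hochschild trace. Their tool is the cyclotomic Frobenius of topological Hochschild homology, whose injectivity is supplied by Hodge-to-de Rham degeneration. Over a perfect field of characteristic $p$, where degeneration can fail, they obtain the inequality for Calabi–Yau algebras under the assumption that it holds.

One would like to remove both the degeneration hypothesis and the Calabi–Yau condition. We do so:

**Theorem 1.1. (Theorem 7.2)** *Let $A\ne0$ be a smooth proper dg algebra over any field. Either $A$ is Morita equivalent to a separable algebra and $\overline{\operatorname{Sdim}}\,A=0$, or $\overline{\operatorname{Sdim}}\,A\geq1/3$.*

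The path algebra of the quiver $\bullet\to\bullet$ attains $1/3$. The same method controls Hochschild homology with coefficients. Define the *slope* of a bimodule $M$ by
$$\mu(M)=\limsup_{n\to\infty}\tfrac1n\sup M^{\otimes n}.$$

**Theorem 1.2. (Theorem 7.3)** *Let $A$ and $B$ be nonzero smooth proper dg algebras with a fully faithful dg functor $\operatorname{Perf}(B)\to\operatorname{Perf}(A)$. For every perfect $B$-bimodule $N$, we have*
$$\operatorname{HH}_i(B;N)=0\quad\text{for } i>\mu(N)+\overline{\operatorname{Sdim}}\,A.$$
*Consequently $\underline{\operatorname{Sdim}}\,B\leq\overline{\operatorname{Sdim}}\,A$.*

**Corollary 1.3. (Corollary 7.4)** *Suppose that both Serre dimensions of $A$ equal $\delta$. Then $\operatorname{HH}_i(A)=0$ for $|i|>\delta$, and $\operatorname{HH}^i(A)=0$ for $i\notin[0,2\delta]$. The $k$-algebra $\operatorname{HH}^0(A)$ is étale.*

For $d$-Calabi–Yau algebras in characteristic $p$, [BGW26, Thm 1.2] gives these bounds assuming degeneration and $p>d$, and étaleness assuming degeneration and $p>2d-2$. From [BGW26] we take the strategy of deducing such statements from the vanishing of traces, applied also to categories of bimodules. The vanishing that we need is the following twisted dg version of a theorem of Lenzing [Len69].

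**Theorem 1.4. (Theorem 6.4)** *Let $A$ be smooth and proper, $M$ a perfect bimodule with $\mu(M)\leq0$, and $E$ a perfect module. Every nilpotent map $f\colon E\to E\otimes_AM$ has trace zero in $\operatorname{HH}_0(A;M)$.*

Let us outline the proof. The pair $(E,f)$ defines a class in $K_0$ of the square-zero extension $A\oplus M[-1]$, and it suffices to show that this class comes from $K_0(A)$. Smoothness provides an approximate Postnikov filtration on perfect modules, which settles the analogous question for extensions of $A$ by a *highly* coconnective ideal. A localization sequence then lets us give up one unit of coconnectivity at the price of one $K$-theoretic degree. We arrive at the desired statement for $K_c$ with $c$ large. Since $c$ is unchanged by extension of the ground field, we may work over $k(x_1,\dots,x_c)$, and return to $K_0$ by taking $c$ residues.

Several ingredients are adapted from earlier work. The relation between twisted endomorphisms and square-zero extensions goes back to Dundas–McCarthy [DM94]. The localization sequence is of the kind studied by Waldhausen [Wal78], and is in substance a case of the pushout theorem of Land–Tamme [LT23]. The residue is the boundary map of Bass's fundamental theorem. The invariance of $K$-theory under coconnective extensions was established, in the presence of a bounded $t$-structure, by Burklund–Levy [BL23] and Efimov [Efi26]. Here no such $t$-structure is assumed.

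**Notation.** Gradings are homological, and modules are right modules. For a dg algebra $R$, we denote by $\mathcal D(R)$ its derived category, by $\operatorname{Hom}$ the morphisms there, and by $K_n(R)$ the $K$-groups of $\operatorname{Perf}(R)$. Tensor products are derived unless stated otherwise. For an $R$-bimodule $M$, we abbreviate $M^{\otimes_Rn}$ to $M^n$, with $M^0=R$. We put $\sup0=-\infty$.

## 2. Twisted traces

In this section, we collect what we need about traces and Serre duality.

*Remark* 2.1. (**[Shk07], [Shk13]**) Let $A$ be smooth and proper. A module or bimodule over $A$ is perfect if and only if its total homology is finite-dimensional. The bimodule $A^*$ is invertible, with inverse $A^!=\operatorname{RHom}_{A^e}(A,A^e)$. For a bimodule $N$, adjunction gives $\operatorname{HH}_0(A;N)^*\cong\operatorname{Hom}_{A^e}(N,A^*)$. Moreover,
$$\operatorname{HH}_i(A;A^!)\cong\operatorname{HH}^{-i}(A),\qquad \operatorname{HH}_i(A;A^*)\cong\operatorname{HH}^i(A)^*,\qquad \operatorname{HH}_i(A)\cong\operatorname{HH}_{-i}(A)^*.$$

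*Construction* 2.2. Let $R$ be a dg $k$-algebra, $N$ a bimodule, and $E$ a perfect module with dual $E^\vee=\operatorname{RHom}_R(E,R)$. The evaluation $E^\vee\otimes_kE\to R$ induces a map
$$\operatorname{RHom}_R(E,E\otimes_RN)\simeq N\otimes_{R^e}(E^\vee\otimes_kE)\longrightarrow N\otimes_{R^e}R,$$
and hence the *trace* $\operatorname{tr}\colon\operatorname{Hom}(E,E\otimes_RN)\to\operatorname{HH}_0(R;N)$. It is cyclic, natural in $N$, and compatible with extension of scalars. The class $\operatorname{ch}(E)=\operatorname{tr}(\mathrm{id}_E)\in\operatorname{HH}_0(R)$ depends only on $[E]\in K_0(R)$.

**Lemma 2.3.** *Let $A$ be smooth and proper, and let $\lambda\colon\operatorname{HH}_0(A;A^*)\to k$ correspond to the identity of $A^*$. For perfect modules $E$ and $E'$, the pairing*
$$\operatorname{Hom}(E',E\otimes_AA^*)\times\operatorname{Hom}(E,E')\longrightarrow k,\qquad(h,g)\longmapsto\lambda(\operatorname{tr}(hg))$$
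*is perfect.*

*Proof.* The pairing comes from a map $\operatorname{RHom}(E',E\otimes_AA^*)\to\operatorname{RHom}(E,E')^*$ which is natural in both variables. For $E=E'=A$ this is the identity of $A^*$, so it is an equivalence for all perfect modules. □

**Definition 2.4.** A map $f\colon E\to E\otimes_AM$ is *nilpotent* if, for some $n$, the iterate
$$f^{(n)}=(f\otimes M^{n-1})\circ\dots\circ(f\otimes M)\circ f\colon E\longrightarrow E\otimes_AM^n$$
vanishes in $\mathcal D(A)$.

*Remark* 2.5. Let $A$ be smooth and proper, and let $M$ and $E$ be perfect. Since $M$ is finitely built from $A\otimes_kA$, tensoring with it raises $\sup$ by a bounded amount. Thus $\mu(M)<\infty$.

Similarly, $\sup\operatorname{RHom}(E,E\otimes M^n)$ exceeds $\sup M^n$ by a bounded amount. If $\mu(M)<0$, every map $E\to E\otimes M$ is therefore nilpotent.

By definition $\mu(A^*)=\overline{\operatorname{Sdim}}\,A$. By Lemma 2.3, the complex $(A^!)^n$ is dual to $(A^*)^{n+1}$, so that $\mu(A^!)=-\underline{\operatorname{Sdim}}\,A$.

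## 3. Cell structures on perfect modules

In this section, we use smoothness to produce a substitute for Postnikov towers. As usual, $X*Y$ denotes the class of objects $Z$ fitting in a triangle $X\to Z\to Y$. This operation is associative.

**Definition 3.1.** Let $R$ be a dg algebra and $b\geq0$. An $R$-module is *$b$-descending* if it belongs to $R[d_1]*\dots*R[d_s]$ for some $s\ge0$ and integers $d_u$ such that $d_v\leq d_u+b$ whenever $u<v$. For $s=0$, this means the zero module.

**Lemma 3.2.** *Let $A\neq0$ be smooth and proper over $k$. There is an integer $b\geq0$ such that, for every field extension $F/k$, every perfect module over $A_F=A\otimes_kF$ is a direct summand of a $b$-descending module.*

*Proof.* The diagonal bimodule is a summand of some $\Pi\in A^e[n_1]*\dots*A^e[n_\ell]$. Put $a=\sup A\geq0$ and $b=(a+1)\ell$. Let $R=A_F$, and let $E$ be a perfect $R$-module. Then $E$ is a summand of
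$$G=E\otimes_R\Pi_F\in(E\otimes_FR[n_1])*\dots*(E\otimes_FR[n_\ell]).$$
As a complex of vector spaces, $E$ is equivalent to its homology. So the $i$-th factor is a finite direct sum of cells $R[d]$, which we list in order of decreasing $d$. Give such a cell the label $(i,d)$ and the *height* $d-(a+1)i$.

We sort the whole list by decreasing height, repeatedly exchanging two neighbours $(i,d),(i',d')$ of which the second is strictly higher. Such neighbours have not been exchanged before, so $i<i'$. It follows that $d'-d>a+1$, and
$$\operatorname{Hom}(R[d'],R[d+1])=H_{d'-d-1}(R)=0.$$
Hence every object of $R[d]*R[d']$ is a direct sum, and also lies in $R[d']*R[d]$. Each exchange therefore yields another cell structure on $G$. In the sorted list, $u<v$ implies $d_v-d_u\leq(a+1)(i_v-i_u)\leq b$. □

## 4. Two localization sequences

In this section, we describe how $K$-theory responds to attaching a cell to an algebra, and to adjoining a variable to the ground field.

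We use additivity, compatibility with filtered colimits, and the localization theorem in the following form [Nee92, BGT13]. Let $Z$ be a perfect module over a dg algebra $\Gamma$, generating a thick subcategory $\mathcal T$. Suppose that tensoring with a bimodule identifies $\mathcal D(\Gamma')$ with the quotient of $\mathcal D(\Gamma)$ by the localizing subcategory generated by $Z$. Then for $n\geq1$ there is a natural exact sequence
$$K_n(\Gamma)\longrightarrow K_n(\Gamma')\xrightarrow{\ \partial\ }K_{n-1}(\mathcal T)\longrightarrow K_{n-1}(\Gamma).\tag{4.1}$$

Fix a dg algebra $R$ over a field $F$. We call a dg bimodule *flat* if it is K-flat as a left $R$-module. Flat bimodules are closed under tensor products, and under exhaustive increasing filtrations which split as graded modules. Ordinary tensor products with them compute derived ones, and the constructions below use ordinary tensor products.

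An *$R$-ring* is a dg algebra with a map from $R$. It is *augmented* if it is equipped with a dg algebra retraction onto $R$.

*Construction* 4.1. Let $B$ be a flat $R$-ring, $W$ a flat bimodule, and $\delta\colon W\to B$ a closed bimodule map of degree $-1$. The $R$-ring obtained by *attaching the cell* $W$ is
$$B\langle W\rangle=\bigoplus_{n\geq0}B\otimes_R(W\otimes_RB)^n,$$
with the concatenation product, and the differential extending $d_B$ and $d_W+\delta$. It has an increasing filtration by $n$, on whose graded pieces $\delta$ disappears. In particular, it is K-flat as a left module over $B$ and over $R$.

An $R$-ring is *cellular* if it is obtained from $R$ by finitely many attachments.

*Example* 4.2. (**Bar–cobar resolution**) Let $D=R\oplus I$ be an augmented $R$-ring with $I$ flat, and put $W_n=I^n[n-1]$. The cobar construction on the bar construction of $I$ over $R$ is the tensor algebra $B_\infty$ on $\bigoplus_{n\geq1}W_n$. On $W_n$, its differential is the sum of the internal differential, the multiplication of adjacent factors $W_n\to W_{n-1}$, and the deconcatenations $W_n\to W_i\otimes_RW_{n-i}$. Thus $B_\infty$ is the union of cellular rings $B_n=B_{n-1}\langle W_n\rangle$, with $B_0=R$.

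The counit $B_\infty\to D$ is a quasi-isomorphism. Indeed, filter $B_\infty$ by the total number of factors $I$. The part with at most one factor maps isomorphically to $D$. For $n\geq2$, the $n$-th graded piece is the tensor product of $I^n$ with $n-1$ contractible two-term complexes, one for each pair of adjacent factors. Consequently,
$$K_*(D)=\operatorname{colim}_nK_*(B_n).$$

**Lemma 4.3.** *Let $B'=B\langle W\rangle$ be as in Construction 4.1. There is an augmented $R$-ring $R^+$ whose augmentation ideal is flat and quasi-isomorphic to $(W\otimes_RB)[-1]$, with the following property. If $n\geq1$ and $K_{n-1}(R)\to K_{n-1}(R^+)$ is surjective, then so is $K_n(B)\to K_n(B')$.*

*Proof.* Let $L=B\oplus(W\otimes_RB)$, with the differential twisted by $w\otimes\beta\mapsto\delta(w)\beta$. This is a dg $(R,B)$-bimodule containing $B$ and mapping to $B'$. Consider the triangular algebra
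$$\Gamma=\begin{pmatrix}R&L\\0&B\end{pmatrix}.$$
A $\Gamma$-module is a triple $\mathcal X=(X,Y,m)$ consisting of an $R$-module, a $B$-module, and a $B$-linear map $m\colon X\otimes_RL\to Y$. The free module is the sum of $Q_1=(R,L,\mathrm{id})$ and $Q_2=(0,B,0)$. Let $Z$ be the cone of the inclusion $Q_2\to Q_1$. The right orthogonal $Z^\perp$ consists of the triples for which the $R$-linear map
$$\sigma\colon X\to Y,\qquad x\mapsto m(x\otimes1)$$
is a quasi-isomorphism.

We claim that the conservative functor $\mathcal D(B')\to Z^\perp$, $Y\mapsto(Y,Y,\text{action})$, is an equivalence. As a functor to $\mathcal D(\Gamma)$, it has a left adjoint $\Phi$ which sends both $Q_i$ to $B'$. The exact sequence
$$0\to(X\otimes_RL)\otimes_BQ_2\to(X\otimes_RQ_1)\oplus(Y\otimes_BQ_2)\to\mathcal X\to0$$
gives
$$\Phi(\mathcal X)=\operatorname{cone}\big(X\otimes_RL\otimes_BB'\longrightarrow(X\otimes_RB')\oplus(Y\otimes_BB')\big).$$
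Filter this cone by the number of factors $W$. The bottom piece is quasi-isomorphic to $Y$. For $r\geq1$, the $r$-th graded piece is
$$\operatorname{cone}\big((X\otimes_RB)\oplus X\longrightarrow(X\otimes_RB)\oplus Y\big)\otimes_R(W\otimes_RB)^r,$$
where the map sends $(z,x)$ to $(z+x\otimes1,-m(z))$. Cancelling the two copies of $X\otimes_RB$ leaves $\operatorname{cone}(\sigma)\otimes_R(W\otimes_RB)^r$, which is acyclic when $\mathcal X\in Z^\perp$. The unit of the adjunction is therefore an equivalence on $Z^\perp$, and the claim follows.

So (4.1) applies with $\Gamma'=B'$. Here $\mathcal T\simeq\operatorname{Perf}(R^+)$, where $R^+$ is the dg endomorphism algebra of $Z$. As a graded bimodule, $R^+=R\oplus B\oplus L[-1]$.

The left actions of $R$ on $Q_1$ and $Q_2$ commute with the inclusion, and give a map $R\to R^+$. The functor $\mathcal X\mapsto X$ gives a retraction $R^+\to R$. Its kernel is the fiber of $B\to L$, which is flat and quasi-isomorphic to $(W\otimes_RB)[-1]$.

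Now assume that $K_{n-1}(R)\to K_{n-1}(R^+)$ is surjective. Then the augmentation is injective on $K_{n-1}$. It factors through $K_{n-1}(\Gamma)$, so $\partial=0$. Hence $K_n(\Gamma)=K_n(R)\oplus K_n(B)$ surjects onto $K_n(B')$. Since $R\to B'$ factors through $B$, we are done. □

**Lemma 4.4.** *For $n\geq1$, there is a surjection $K_n(B\otimes_FF(x))\to K_{n-1}(B)$ which is natural in the dg $F$-algebra $B$.*

*Proof.* Let $\mathcal O=F[x]_{(x)}$, so that $F(x)=\mathcal O[1/x]$. Apply (4.1) to $\Gamma=B\otimes_F\mathcal O$ and $Z=\Gamma/x$. Restriction of scalars defines a functor $\rho\colon\mathcal T\to\operatorname{Perf}(B)$, and our map is $\rho_*\partial$.

Define $i\colon\operatorname{Perf}(B)\to\mathcal T$ by
$$i(Y)=\operatorname{cone}(x\colon Y\otimes_F\mathcal O\to Y\otimes_F\mathcal O).$$
Then $\rho i\simeq\mathrm{id}$. By additivity, the image of $i_*$ vanishes in $K_{n-1}(\Gamma)$, and so lies in the image of $\partial$. □

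## 5. Dévissage in high degree

In this section, we combine Lemmas 3.2 and 4.3. Let $R\neq0$ be a dg algebra over a field, $V$ an $R$-bimodule, and $b,e\geq0$ integers such that:

1. every perfect $R$-module is a summand of a $b$-descending module;
2. $\sup V^w\leq e$ for every $w\geq0$.

We set $c=b+e+2$.

**Definition 5.1.** For an $R$-module $X$, put
$$\|X\|=\sup_{w\geq0}\ \sup(X\otimes_RV^w)\in\mathbb Z\cup\{\pm\infty\}.$$
A bimodule $N$ has *depth $\geq j$* if $\|X\otimes_RN\|\leq\|X\|-j$ for every $X$.

*Remark* 5.2. We have $\sup X\leq\|X\|$, $\|X[1]\|=\|X\|+1$, and $\|R\|\leq e$. An upper bound for $\|-\|$ passes to summands, direct sums, extensions, and exhaustive increasing filtrations. The same is then true of a lower bound for depth.

Lower bounds for depth add under tensor products, and increase by one under $[-1]$. Both $R$ and $V$ have depth $\geq0$. It follows that a cellular $R$-ring whose cells have depth $\geq0$ has depth $\geq0$ as a bimodule.

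**Lemma 5.3.** *Let $D=R\oplus I$ be an augmented $R$-ring, with $I$ flat of depth $\geq c$. Then $K_0(R)\to K_0(D)$ is surjective.*

*Proof.* Let $P$ be a perfect $D$-module, $G=P\otimes_DR$, and $C$ the cone of the $R$-linear map $P\to G$. Since $\|D\|\leq e$, we have $\|P\|<+\infty$.

The bar complex over $R$ gives $C$ an exhaustive filtration with graded pieces $P\otimes_RI^n[n]$ for $n\geq1$. Thus $\|C\|\leq\|P\|-c+1$. The triangle $C[-1]\to P\to G$ then gives $\|P\|\leq\max(\|P\|-c,\|G\|)$. We conclude that
$$\|P\|\leq\|G\|,\qquad\|C\|\leq\|G\|-c+1.\tag{5.1}$$

After adding to $P$ a perfect module induced from $R$, we may assume that $G$ is $b$-descending, say $G\in R[d_1]*\dots*R[d_s]$. We show by induction on $s$ that $[P]$ is a multiple of $[D]$. If $s=0$, then $P\simeq0$ by (5.1).

If $s>0$, then $\|G\|\leq d_1+b+e$, so (5.1) gives $\sup C\leq d_1-1$. Hence $H_{d_1}(P)\to H_{d_1}(G)$ is surjective, and the first cell $R[d_1]\to G$ is the base change of a map $D[d_1]\to P$. The cone $P'$ of this map satisfies $P'\otimes_DR\in R[d_2]*\dots*R[d_s]$, so the induction hypothesis applies to it. □

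**Proposition 5.4.** *Let $B$ be a cellular $R$-ring whose cells have depth $\geq0$. Then $K_c(R)\to K_c(B)$ is surjective.*

*Proof.* Consider the following assertions, the first for $0\leq n<c$ and the second for $0<n\leq c$.

- $(\mathrm a_n)$ The map $K_n(R)\to K_n(D)$ is surjective for every augmented $R$-ring $D$ whose augmentation ideal is flat of depth $\geq c-n$.
- $(\mathrm b_n)$ The map $K_n(R)\to K_n(B)$ is surjective for every cellular $R$-ring $B$ whose cells have depth $\geq c-n$.

Lemma 5.3 is $(\mathrm a_0)$, and we want $(\mathrm b_c)$.

Assume $(\mathrm a_{n-1})$. Let $B$ be as in $(\mathrm b_n)$, and attach a further cell $W$ of depth $\geq c-n$. By Remark 5.2, the bimodule $(W\otimes_RB)[-1]$ has depth $\geq c-n+1$. So $(\mathrm a_{n-1})$ applies to the ring $R^+$ of Lemma 4.3, and $K_n(B)\to K_n(B\langle W\rangle)$ is surjective. Induction on the number of cells gives $(\mathrm b_n)$.

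Assume $(\mathrm b_n)$ with $n<c$, and let $D=R\oplus I$ be as in $(\mathrm a_n)$. Since $c-n\geq1$, the cells $I^r[r-1]$ of Example 4.2 have depth at least
$$r(c-n)-(r-1)\geq c-n.$$
Hence $K_n(R)$ surjects onto every $K_n(B_r)$, and so onto their colimit $K_n(D)$. This is $(\mathrm a_n)$. □

## 6. From $K$-theory to traces

In this section, we prove Theorem 1.4. Let $A\neq0$ be smooth and proper over $k$, and $M$ a perfect bimodule. We choose a cofibrant model of $M$, which is then cofibrant on each side. Let
$$D=A\oplus M[-1]$$
be the trivial square-zero extension.

**Proposition 6.1.** *If $\mu(M)\leq0$, then $K_0(A)\to K_0(D)$ is an isomorphism.*

*Proof.* The map is split injective. By Example 4.2, it suffices to show that $K_0(A)\to K_0(B_r)$ is surjective for each $r\geq1$, where $B_r$ is cellular with cells $M^n[-1]$ for $1\leq n\leq r$.

Since $\mu(M)<1/r$, there is an integer $e\geq0$ such that $\sup M^n\leq n/r+e$ for all $n\geq0$. Put $V=\bigoplus_{n=1}^rM^n[-1]$. Then $V^w$ is a sum of bimodules $M^n[-w]$ with $n\leq rw$, so $\sup V^w\leq e$.

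Take $b$ from Lemma 3.2, put $c=b+e+2$, and let $F=k(x_1,\dots,x_c)$. The pair $(A_F,V_F)$ satisfies the hypotheses of Section 5 with the same $b$ and $e$. The cells of $B_r\otimes_kF$ are summands of $V_F$, and so have depth $\geq0$. Applying Lemma 4.4 $c$ times gives a commutative square
$$\begin{array}{ccc}K_c(A_F)&\longrightarrow&K_c(B_r\otimes_kF)\\\downarrow&&\downarrow\\K_0(A)&\longrightarrow&K_0(B_r)\end{array}$$
with surjective vertical maps. The top map is surjective by Proposition 5.4. Therefore the bottom map is surjective. □

*Construction* 6.2. Let $E$ be a cofibrant perfect $A$-module, and $f\colon E\to E\otimes_AM$ a chain map. View $f$ as a map of degree $-1$ from $E$ to $E\otimes_AM[-1]$, and extend it $D$-linearly to an endomorphism of $E\otimes_AD$. This endomorphism is closed and has square zero. Adding it to the differential yields a dg $D$-module $P(E,f)$.

**Lemma 6.3.** *If $f$ is nilpotent, then $P(E,f)$ is K-projective and perfect.*

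*Proof.* Let $\mathcal P$ be the thick subcategory generated by $D$ in the homotopy category of dg $D$-modules. We must show that $P(E,f)\in\mathcal P$. We use two observations.

1. A null-homotopy of $f$ gives an isomorphism $P(E,f)\cong P(E,0)=E\otimes_AD$, and the latter module lies in $\mathcal P$.
2. Suppose that a chain map $P(E,f)\to P(E',f')$ has null-homotopic reduction $E\to E'$. Extending the homotopy $D$-linearly, we see that the map is homotopic to one with reduction zero. Since $M[-1]$ has square zero, the composite of two such maps is null-homotopic.

Put $f_n=f\otimes M^n$ and $P_n=P(E\otimes M^n,f_n)$. As $f_{n+1}=f_n\otimes M$, the map $f_n$ induces a chain map $P_n\to P_{n+1}$. Its cone is $P(\operatorname{cone}(f_n),g)$, where
$$g\colon\operatorname{cone}(f_n)\to\operatorname{cone}(f_{n+1})$$
has components $f_n$ and $f_{n+1}$. The identity of the common term $E\otimes M^{n+1}$ provides a null-homotopy of $g$. By (1), the cone of $P_n\to P_{n+1}$ lies in $\mathcal P$. The same then holds for the cone of every composite $P_0\to P_n$.

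If $f^{(m)}=0$, then both $P_0\to P_m$ and $P_m\to P_{2m}$ have null-homotopic reduction. By (2), the map $P_0\to P_{2m}$ is null-homotopic. So $P_0[1]$ is a summand of its cone. □

**Theorem 6.4.** *If $\mu(M)\leq0$, then every nilpotent map $f\colon E\to E\otimes_AM$ with $E$ perfect has $\operatorname{tr}(f)=0$. If $\mu(M)<0$, this holds for every $f$.*

*Proof.* The exact sequence $0\to M[-1]\to D\to A\to0$ of $(D,A)$-bimodules has a connecting map $\theta\colon A\to M$. Let $D$ act on the right through the augmentation. Composing $\theta$ with $D\to A$ then gives a morphism $D\to M$ in the derived category of $D$-bimodules, and hence a map
$$\Theta\colon\operatorname{HH}_0(D)\longrightarrow\operatorname{HH}_0(D;M)\longrightarrow\operatorname{HH}_0(A;M).$$
By the naturality of traces, every perfect $D$-module $P$ satisfies
$$\Theta(\operatorname{ch}P)=\operatorname{tr}\big(P\otimes_D\theta\colon P\otimes_DA\to(P\otimes_DA)\otimes_AM\big).$$

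For $P=P(E,f)$, Lemma 6.3 allows us to compute with ordinary tensor products. Thus $P\otimes_D\theta$ is the connecting map of
$$0\to E\otimes_AM[-1]\to P(E,f)\to E\to0,$$
which is $\pm f$. The modules $P(E,f)$ and $P(E,0)$ have the same image in $K_0(A)$, so by Proposition 6.1 they have the same class in $K_0(D)$. Applying $\Theta\circ\operatorname{ch}$ gives $\operatorname{tr}(f)=0$. The last assertion follows from Remark 2.5. □

*Example* 6.5. Take $M=A[-i]$ with $i\geq0$. Then nilpotent endomorphisms of a perfect module $E$, and all elements of $\operatorname{Ext}^{-i}(E,E)$ for $i>0$, have zero Hochschild trace. In characteristic $0$, this is [BGW26, Thm 1.3].

## 7. From traces to Serre dimension

In this section, we apply Theorem 6.4 to categories of bimodules. Let $A$ and $B$ be nonzero smooth proper dg $k$-algebras. The algebra $\Lambda=B^{\mathrm{op}}\otimes_kA$ is smooth and proper, and its modules are the $(B,A)$-bimodules. A perfect $B$-bimodule $N$ gives a perfect $\Lambda$-bimodule $M_N=N\otimes_kA^*$, which satisfies
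$$X\otimes_\Lambda M_N=N\otimes_BX\otimes_AA^*,\qquad\mu(M_N)\leq\mu(N)+\overline{\operatorname{Sdim}}\,A.$$
We have $M_{B^*}\simeq\Lambda^*$. For a bimodule map $\psi\colon N\to B^*$, a perfect $\Lambda$-module $X$, and a map $f\colon X\to X\otimes_\Lambda M_N$, the naturality of traces gives
$$\operatorname{tr}\big((\psi\otimes_BX\otimes_AA^*)\circ f\big)=(\psi\otimes_kA^*)_*\operatorname{tr}(f).\tag{7.1}$$

**Proposition 7.1.** *Suppose that $\mu(N)+\overline{\operatorname{Sdim}}\,A<0$. Then for every $\psi\colon N\to B^*$ and every perfect $(B,A)$-bimodule $X$, the map $\psi\otimes_BX$ vanishes in $\mathcal D(\Lambda)$.*

*Proof.* By Theorem 6.4, the right side of (7.1) is zero for every $f$. By Lemma 2.3 for $\Lambda$, we get $\psi\otimes_BX\otimes_AA^*=0$. Since $A^*$ is invertible, the result follows. □

**Theorem 7.2.** *If $\overline{\operatorname{Sdim}}\,A<1/3$, then $A$ is Morita equivalent to a separable $k$-algebra, and $\overline{\operatorname{Sdim}}\,A=0$.*

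*Proof.* Let $B$ be the path algebra of $\bullet\to\bullet$, so that a $(B,A)$-bimodule is a map $X=(X_1\to X_2)$ of dg $A$-modules. Let $Y$ be its fiber, with the canonical maps $\iota\colon Y\to X_1$ and $\pi\colon X_2\to Y[1]$. Consider the two rotations
$$T^-X=(Y\xrightarrow{\iota}X_1),\qquad T^+X=(X_2\xrightarrow{\pi}Y[1]).$$
They are given by tensoring with the $B$-bimodules $T^\pm B$.

The functor $T^+$ takes the inclusion of projectives $(0\to k)\to(k\to k)$ to the surjection of injectives $(k\to k)\to(k\to0)$. Hence $T^+B\simeq B^*$. The functor $T^-$ acts by
$$(k\to0)\longmapsto(k\to k)\longmapsto(0\to k)\longmapsto(k\to0)[-1],$$
so $N=T^-B$ has slope $-1/3$.

Now form the composite
$$\psi_X\colon T^-X\longrightarrow(Y\to0)\longrightarrow(0\to Y[1])\longrightarrow T^+X,$$
whose middle arrow is the connecting map of the extension $(Y\xrightarrow{=}Y)$ of $(Y\to0)$ by $(0\to Y)$. Each step is obtained by tensoring the case $X=B$ with $X$. Thus $\psi_X=\psi\otimes_BX$ for a bimodule map $\psi\colon N\to B^*$. By Proposition 7.1, $\psi_X=0$ for all perfect $X$.

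For any two arrows $U$ and $U'$, there is a natural exact sequence
$$\operatorname{Hom}(U_1,U'_1[-1])\oplus\operatorname{Hom}(U_2,U'_2[-1])\to\operatorname{Hom}(U_1,U'_2[-1])\to\operatorname{Hom}(U,U').$$
For $U=T^-X$ and $U'=T^+X$, the middle term is $\operatorname{End}(Y)$, and $\psi_X$ is the image of $\pm\mathrm{id}_Y$. So
$$\mathrm{id}_Y=\pi[-1]\circ\beta+\alpha\circ\iota$$
for some $\alpha$ and $\beta$. Composing with $\iota$ gives $\iota=\iota\alpha\iota$. Every morphism of $\operatorname{Perf}(A)$ occurs as such an $\iota$.

The homotopy category of $\operatorname{Perf}(A)$ is idempotent complete with finite-dimensional morphism spaces, hence Krull–Schmidt. If $\iota$ is a nonzero map between indecomposables, then $\alpha\iota$ and $\iota\alpha$ are nonzero idempotents, so $\iota$ is invertible. No nonzero perfect module is isomorphic to a nontrivial shift of itself. Let $G$ be the sum of the indecomposable summands of $A$, taking one from each isomorphism class up to shift. Then $G$ is a generator, and $\operatorname{REnd}(G)$ is quasi-isomorphic to a product $S$ of division algebras in degree $0$.

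The algebra $S$ is smooth, being Morita equivalent to $A$. Its enveloping algebra is Frobenius, so a bimodule of finite projective dimension is projective. Thus $S$ is separable. Finally, all tensor powers of $S^*$ are nonzero and concentrated in degree $0$, so the Serre dimensions vanish. □

**Theorem 7.3.** *Suppose that there is a fully faithful dg functor $\operatorname{Perf}(B)\to\operatorname{Perf}(A)$, and let $N$ be a perfect $B$-bimodule. Then $\operatorname{HH}_i(B;N)=0$ for $i>\mu(N)+\overline{\operatorname{Sdim}}\,A$. In particular, $\underline{\operatorname{Sdim}}\,B\leq\overline{\operatorname{Sdim}}\,A$.*

*Proof.* Replacing $N$ by $N[-i]$, we may assume that $i=0$ and $\mu(N)+\overline{\operatorname{Sdim}}\,A<0$. The functor is given by a perfect $(B,A)$-bimodule $X$, and full faithfulness says that $X\otimes_A\operatorname{RHom}_A(X,A)\simeq B$ as $B$-bimodules.

For any $\psi\colon N\to B^*$, Proposition 7.1 gives $\psi\otimes_BX=0$. Tensoring with $\operatorname{RHom}_A(X,A)$ gives $\psi=0$. By Remark 2.1, this means that $\operatorname{HH}_0(B;N)=0$.

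For the last assertion, take $N=B^!$. It has slope $-\underline{\operatorname{Sdim}}\,B$, and $\operatorname{HH}_0(B;B^!)=\operatorname{HH}^0(B)\neq0$. □

**Corollary 7.4.** *Write $\overline\delta=\overline{\operatorname{Sdim}}\,A$ and $\underline\delta=\underline{\operatorname{Sdim}}\,A$. Then $\operatorname{HH}_i(A)=0$ for $|i|>\overline\delta$, and $\operatorname{HH}^i(A)=0$ for $i\notin[\underline\delta-\overline\delta,\,2\overline\delta]$. If $\underline\delta=\overline\delta$, then $\operatorname{HH}^0(A)$ is an étale $k$-algebra.*

*Proof.* For the bounds, apply Theorem 7.3 with $B=A$ and $N=A,\ A^!,\ A^*$, and use Remarks 2.1 and 2.5.

Suppose that $\underline\delta=\overline\delta$. This hypothesis is preserved by field extensions, so it suffices to show that the finite-dimensional commutative algebra $\operatorname{HH}^0(A)$ is reduced. Take $B=A$, $X=A$ and $N=A^!$. Then $M=M_N$ is invertible with $\mu(M)\leq0$, and there is an isomorphism $u\colon X\to X\otimes_\Lambda M$. The formula $\gamma(z)=u^{-1}(z\otimes M)u$ defines a ring automorphism of $\operatorname{End}(X)=\operatorname{HH}^0(A)$, and
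$$(uz)^{(n)}=u^{(n)}\circ\gamma^{n-1}(z)\cdots\gamma(z)\,z.$$

Let $z$ be nilpotent. The nilradical is a nilpotent ideal preserved by $\gamma$, so $uz$ is nilpotent. By Theorem 6.4, $\operatorname{tr}(uz)=0$. Since $A^*$ is invertible, every map $X\otimes_\Lambda M\to X\otimes_\Lambda\Lambda^*$ has the form $\psi\otimes_AA^*$ for some $\psi\colon A^!\to A^*$. By (7.1), $uz$ pairs to zero with all of them. Lemma 2.3 now gives $uz=0$, and so $z=0$. □
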